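\documentclass[smallextended]{svjour3}
\smartqed
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{algorithm,algorithmic}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\lmax}{\lambda_{\max}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Est}{Est}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Guard}{Guard}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator*{\argmin}{argmin}

\begin{document}

\title{Radial Duality and the Matrix-Vector Complexity of Semidefinite Programming}
\author{Claude}
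\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Radial duality turns a semidefinite program into the minimization of a largest eigenvalue. Subgradient methods solve this problem with $O(\epsilon^{-2})$ extreme eigenvectors, which cost $\tO(\epsilon^{-5/2})$ matrix-vector products. Smoothing methods take only $\tO(\epsilon^{-1})$ iterations, but each one involves the whole spectrum. We show that the accelerated rate is attainable at an amortized cost of polylogarithmically many eigenvector computations per iteration. In the standard $\ell_1$ normalization, a randomized method solves semidefinite programs with $\tO(\epsilon^{-3/2})$ matrix-vector products and $\tO(N\epsilon^{-3/2})$ arithmetic operations, where $N$ is the input size. It needs no assumption on ranks or eigenvalue gaps. We prove that no randomized method has a better exponent for the number of products, and that in the Euclidean normalization the classical exponent $5/2$ is optimal. The main tool is a variant of mirror prox whose trajectory has bounded quadratic variation on every dyadic time scale.
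\end{abstract}

\section{Introduction}
Renegar~\cite{Renegar2016} showed that a conic program with a known interior point is equivalent to a Lipschitz minimization problem that requires no projections onto the cone. Grimmer~\cite{GrimmerI,GrimmerII} developed this equivalence into a general theory of radial duality. Semidefinite programming is a leading motivation for both authors, because the gauge of a spectrahedron is a single extreme eigenvalue.

After normalizing the interior point, a semidefinite program takes the form
\begin{equation}\label{eq:primal}
p^*=\max_{x\in\RR^m}\{1+c^Tx \mid \cA x\preceq I\},\qquad \cA x=\sum_{i=1}^m x_iA_i,
\end{equation}
with symmetric $n\times n$ matrices $A_i$. Its radial dual is
\begin{equation}\label{eq:dual}
d^*=\min_{y\in\RR^m}F(y),\qquad F(y)=\max\{1-c^Ty,\ \lmax(\cA y)\}.
\end{equation}
Fix a norm on $\RR^m$. Suppose we know numbers $D\geq R>0$ such that some maximizer of~\eqref{eq:primal} has norm at most $D$, and
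$$\max\{|c^Tx|,\|\cA x\|\}\leq \|x\|/R\qquad\text{for all }x.$$
The latter condition says that the ball of radius $R$ is feasible and has nonnegative objective values. We call $\kappa=D/R$ the {\it condition number} in this norm. An {\it $\epsilon$-solution} is a feasible $x$ with $1+c^Tx\geq p^*/(1+\epsilon)$.

Subgradient methods on~\eqref{eq:dual} find an $\epsilon$-solution in $O((\kappa/\epsilon)^2)$ iterations for the Euclidean norm~\cite{Renegar2016,Grimmer2018}. Mirror descent does the same for the $\ell_1$ norm, up to a logarithm. Each iteration needs one approximate eigenvector, which the Lanczos method computes from $\tO(\sqrt{\kappa/\epsilon})$ matrix-vector products~\cite{KW1992}. Smoothing~\cite{Renegar2019} lowers the iteration count to $\tO(\kappa/\epsilon)$. However, its gradients are matrix exponentials, which cost about as much as the projections that the radial approach was meant to avoid.

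This raises the question of whether one method can have both the accelerated rate and the cheap iterations. We answer it by determining, up to logarithmic factors, the dimension-free number of matrix-vector products needed for an $\epsilon$-solution:
\begin{align*}
\widetilde\Theta\big((\kappa/\epsilon)^{3/2}\big)&\quad\text{when $\kappa$ is measured in the $\ell_1$ norm,}\\
\widetilde\Theta\big((\kappa/\epsilon)^{5/2}\big)&\quad\text{when $\kappa$ is measured in the Euclidean norm.}
\end{align*}

\paragraph{Connections To Prior Works.}
In the $\ell_1$ norm, \eqref{eq:dual} reduces to the game
\begin{equation}\label{eq:game}
\min_{y\in\Delta_m}\lmax(\cA y)=\max_{X\succeq0,\ \tr X=1}\ \min_i\,\langle A_i,X\rangle,\qquad \|A_i\|\leq1,
\end{equation}
where $\Delta_m$ is the simplex. This is the usual setting for multiplicative weights methods in semidefinite programming~\cite{AroraKale}. Mirror prox~\cite{Nemirovski2004} and smoothing~\cite{Nesterov2007} solve it with $\tO(1/\epsilon)$ full matrix exponentials. Several works replace these by randomized sketches~\cite{BBN2013,dAEK2014,GarberHazan,CDST2019}. The best dimension-free bound we are aware of is $\tO(\epsilon^{-5/2})$ products, attained by Baes, B\"urgisser and Nemirovski~\cite{BBN2013} and by Carmon, Duchi, Sidford and Tian~\cite{CDST2019}. Faster eigenvector methods are known under strict complementarity and low-rank assumptions~\cite{DingGrimmer}.

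Our gradient estimator is assembled from known parts. Its basic step is the Hutch++ trace estimator of Meyer, Musco, Musco and Woodruff~\cite{Hutchpp}. Dharangutte and Musco~\cite{DM2021} applied it to differences of a slowly changing matrix, and Woodruff, Zhang and Zhang~\cite{WZZ2022} arranged such differences in a binary tree. Those works take the matrix sequence as given. Here we must design an optimization method whose iterates are regular enough for the tree to be cheap. Variance-reduced methods for games~\cite{CJST2019,AM2022} regularize towards one reference point, and Allen-Zhu~\cite{AllenZhu2018} uses several geometrically weighted regularizers to make gradients small.

Our lower bounds use the observation of Braverman, Hazan, Simchowitz and Woodworth~\cite{BHSW2020} that the unexplored part of a Wishart matrix is again Wishart. Related arguments give lower bounds for principal component analysis~\cite{SEAR2018} and gradient-free optimization~\cite{Dorn2026}. Recent oracle bounds for neighboring problems concern linear minimization oracles~\cite{GrimmerLiu} and positive linear programs~\cite{DK2026}.

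\paragraph{Our Contributions.}
We give (i) a method that solves~\eqref{eq:primal} and~\eqref{eq:game} with a factor $1/\epsilon$ fewer products than the bounds above, (ii) a multiscale form of mirror prox, which is the source of this saving, and (iii) matching lower bounds.

\paragraph{Acceleration at the price of eigenvectors.}
Theorem~\ref{thm:game} solves~\eqref{eq:game} by applying matrix exponentials to $\tO(1/\epsilon)$ vectors in total. Up to logarithms, each application costs the same as one Lanczos evaluation of the gauge. The total is also, up to logarithms, what Hutch++ spends to estimate a {\it single} smoothed gradient to accuracy $\epsilon$. Theorem~\ref{thm:radial} transfers the result to~\eqref{eq:primal} by radial duality.

\paragraph{Bounded variation on every time scale.}
The iterates of mirror prox have $\sum_t\|z_{t+1}-z_t\|^2=\tO(1)$. For every $s$th iterate, this only bounds the corresponding sum by $\tO(s)$. We keep one anchor point for each dyadic scale $s$, refresh it every $s$ iterations, and regularize towards it with weight $1/s$. This slows convergence by one logarithm. In return, the squared distances between anchors on neighboring scales sum to $\tO(1)$ over the entire run.

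\paragraph{Optimality of the exponents.}
Theorem~\ref{thm:lower} shows that neither exponent above can be lowered, even by a randomized method with unlimited computation. The hard instances have dimension polynomial in $\kappa/\epsilon$, so the logarithms of the dimension in the upper bounds do not affect the comparison. These are bounds on products. They do not constrain methods that read and factor the matrices.

\paragraph{Outline}
Section~\ref{sec:game} rewrites~\eqref{eq:game} so that no matrix needs to be normalized. Section~\ref{sec:est} describes the randomized estimator. Section~\ref{sec:method} presents the method and proves the upper bounds, and Section~\ref{sec:lower} proves the lower bounds.

\subsection{Application to Semidefinite Feasibility}
Consider the system $\langle A_i,X\rangle\geq b_i$, $X\succeq0$, $\tr X=1$, where $\|A_i\|,|b_i|\leq1$. Apply Theorem~\ref{thm:game} to the matrices $(A_i-b_iI)/2$ with accuracy $\epsilon/2$. Either the returned $X$ violates no constraint by more than $\epsilon$, or the returned $y$ has $\sum_iy_i(A_i-b_iI)\prec0$, which proves infeasibility. The cost is $\tO(\epsilon^{-3/2})$ times the input size. A slack coordinate handles $\tr X\leq1$, and bisection handles a linear objective. The matrix $X$ is returned in factored form with rank $\tO(1/\epsilon)$. This rank is also optimal up to logarithms (Remark~\ref{rem:rank}).

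\subsection{Notation}
For matrices, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ are the operator, Frobenius and trace norms. A {\it product} is one evaluation of either
$$(y,v)\mapsto(\cA y)v\qquad\text{or}\qquad(u,v)\mapsto(u^TA_iv)_{i=1}^m.$$
Each takes $O(N)$ operations, where $N$ is $m+n$ plus the total number of nonzero entries in the $A_i$. We work in exact real arithmetic, with unit cost for scalar exponentials, logarithms, square roots and Gaussian samples. The notation $\tO$ hides fixed powers of logarithms of $m,n,\kappa,1/\epsilon$ and $1/\delta$, where $\delta$ is the failure probability. We have not optimized these powers. The symbols $c_0,C_0,C_1,\dots$ denote positive absolute constants.

\section{The Eigenvalue Game}\label{sec:game}
Normalizing a matrix exponential exactly would require its trace, which products only let us estimate. We therefore replace the constraint $\tr X=1$ in~\eqref{eq:game} by an exact penalty. For $1\leq i\leq m$, let
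$$B_{i\pm}=(A_i\pm2I)/3,\qquad \beta_{i\pm}=\pm2/3.$$
These $2m$ matrices have norm at most one. Write $\cB y=\sum_k y_kB_k$ and $\cB^*X=(\tr(B_kX))_k$. On the set $\cZ$ of pairs $z=(y,X)$ with $y\in\Delta_{2m}$ and $X\succeq0$, define
$$G(z)=(\cB^*X-\beta,\ -\cB y),\qquad \|z\|^2=\|y\|_1^2+\|X\|_1^2.$$
With $\|\cdot\|_*$ the dual norm, we have
\begin{equation}\label{eq:skew}
\langle G(z)-G(z'),z-z'\rangle=0,\qquad\|G(z)-G(z')\|_*\leq\|z-z'\|.
\end{equation}
The {\it trace} of $z$ means $\tr X$. We identify a vector $e\in\RR^{2m}$ with the pair $(e,0)$. Putting $\bar y_i=y_{i+}+y_{i-}$, we measure progress by
\begin{align*}
\gap(z)&=\lmax(\cA\bar y)-3\min_k(\cB^*X-\beta)_k\\
&=\lmax(\cA\bar y)-\min_i\langle A_i,X\rangle+2|\tr X-1|.
\end{align*}

\begin{lemma}\label{lem:gap}
The function $\gap$ is $4$-Lipschitz on $\cZ$, and
$$\gap(z)=3\max\{\langle G(z),z-z'\rangle\mid z'\in\cZ\text{ has trace one}\}.$$
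Moreover, $\gap(z)\geq|\tr X-1|$. If $X\neq0$, then
$$\gap(z)\geq\lmax(\cA\bar y)-\min_i\langle A_i,X/\tr X\rangle.$$
\end{lemma}
\begin{proof}
The Lipschitz bound follows from $\|A_i\|\leq1$. If $\tr X'=1$, then
$$\langle G(z),z-z'\rangle=\tfrac13\langle\cA\bar y,X'\rangle-(\cB^*X-\beta)^Ty',$$
and maximizing over $z'$ gives the formula. The next claim holds because
$$\min_i\langle A_i,X\rangle\leq\lmax(\cA\bar y)\tr X\leq\lmax(\cA\bar y)+|\tr X-1|.$$
The last holds because $\|X-X/\tr X\|_1=|\tr X-1|$. \qed
\end{proof}

We use the relative entropy
$$\KL(z,z')=\sum_ky_k\log(y_k/y_k')+\tr(X\log X-X\log X'-X+X'),$$
where $y'>0$ and $X'\succ0$. Let $w_0=(\mathbf 1/(2m),I/n)$ and $\psi(z)=\KL(z,w_0)$. Then $\psi(z)\leq\log(2mn)$ whenever $z$ has trace one. The following form of Pinsker's inequality is verified in the appendix.

\begin{lemma}\label{lem:pinsker}
If $z,z'$ have trace at most $8$, then $\|z-z'\|\leq17$ and $\KL(z,z')\geq\|z-z'\|^2/32$.
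\end{lemma}

All averages of points are taken in logarithmic coordinates. Thus $\mean(z_1,\dots,z_s)$ has matrix part $\exp(\frac1s\sum_t\log X_t)$, and its vector part is proportional to $\exp(\frac1s\sum_t\log y_t)$. The functions $\tr\exp$ and $\log\sum\exp$ are convex. Hence the trace of the mean is at most the average of the traces, and every $u\in\cZ$ has
\begin{equation}\label{eq:mean}
\KL(u,\mean(z_1,\dots,z_s))\leq\frac1s\sum_{t=1}^s\KL(u,z_t).
\end{equation}

\section{Estimation from Matrix-Vector Products}\label{sec:est}
Only the component $\cB^*X$ of $G$ is expensive. This section records the properties of Hutch++~\cite{Hutchpp} that we need, followed by a bound for sums of its errors.

Let $\Delta$ be a symmetric matrix and let $b\geq4$ be an integer, called the {\it budget}. If $2b\geq n$, put $\Pi=I$. Otherwise, multiply $\Delta$ by $2b$ standard Gaussian vectors, and let $\Pi$ project orthogonally onto a $2b$-dimensional subspace containing the results. Next draw fresh standard Gaussian vectors $\xi_1,\dots,\xi_b$ and set
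$$\Omega=\frac1b\sum_{k=1}^b\xi_k\xi_k^T,\qquad\Est(\Delta,b)=\cB^*\big(\Pi\Delta+(I-\Pi)\Delta\Omega\big).$$
This takes at most $5b$ multiplications by $\Delta$ and $3b$ further products. Orthogonalizing and projecting take $O(nb^{3/2})$ operations, using any matrix multiplication exponent below $5/2$~\cite{DDH2007}. Classical linear algebra would take $O(nb^2)$.

\begin{proposition}\label{prop:est}
Let $e=\Est(\Delta,b)-\cB^*\Delta$ and $\sigma=4\|(I-\Pi)\Delta\|_F/\sqrt b$. There is a constant $C_0\geq1$ such that $\sigma\leq C_0\|\Delta\|_1/b$ with probability at least $1-7e^{-b}$. Conditionally on $\Pi$,
\begin{equation}\label{eq:mgf}
\EE\exp(h^Te)\leq\exp(\sigma^2\|h\|_1^2)\qquad\text{whenever }\sigma\|h\|_1\leq1.
\end{equation}
If $\Delta=Y^2$ with $Y$ symmetric, then~\eqref{eq:mgf} also holds for $e=\cB^*(UU^T-\Delta)$, where $U$ is the factor with at most $3b$ columns given by
\begin{equation}\label{eq:round}
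UU^T=Y\big(\Pi+(I-\Pi)\Omega(I-\Pi)\big)Y.
\end{equation}
\end{proposition}
\begin{proof}
Let $s_1\geq s_2\geq\dots$ be the singular values of $\Delta$. Apply~\cite[Theorem~10.7]{HMT2011} with target rank and oversampling both equal to $b$. It shows that, with probability at least $1-7e^{-b}$, the quantity $\|(I-\Pi)\Delta\|_F^2$ is at most an absolute constant times $\sum_{j>b}s_j^2$. This sum is at most $s_{b+1}\|\Delta\|_1\leq\|\Delta\|_1^2/b$, which proves the first claim.

Next, $h^Te=\tr(M(\Omega-I))$, where $M$ is the symmetric part of $(\cB h)(I-\Pi)\Delta$. We have $\|M\|_F\leq\sigma\|h\|_1\sqrt b/4$, so the eigenvalues of $M/b$ lie in $[-1/4,1/4]$. A standard normal $\xi$ has $\EE e^{\lambda(\xi^2-1)}\leq e^{2\lambda^2}$ for $|\lambda|\leq1/4$. Diagonalizing $M$ gives $\EE\exp(h^Te)\leq\exp(2\|M\|_F^2/b)$, which implies~\eqref{eq:mgf}.

For~\eqref{eq:round}, the same identity holds with $M=Z^T(\cB h)Z$ and $Z=Y(I-\Pi)$. The same bound on $\|M\|_F$ holds too, since
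$$\|M\|_F\leq\|\cB h\|\,\|ZZ^T\|_F=\|\cB h\|\,\|(I-\Pi)\Delta(I-\Pi)\|_F.\eqno\qed$$
\end{proof}

By Markov's inequality, \eqref{eq:mgf} implies
\begin{equation}\label{eq:tail}
\PP(\|e\|_\infty>\chi\sigma)\leq4me^{1-\chi}\qquad\text{for all }\chi>0.
\end{equation}
The scales of our errors will depend on the trajectory. The next lemma, proved in the appendix by a standard peeling argument, allows for this.

\begin{lemma}\label{lem:mart}
Let $(\cF_k)$ be a finite filtration. Suppose $s_k\geq0$ is $\cF_k$-measurable, $\omega_k$ is $\cF_{k+1}$-measurable, and $\EE[e^{\lambda\omega_k}\mid\cF_k]\leq e^{\lambda^2s_k^2}$ whenever $|\lambda|s_k\leq1$. Let $s=(\sum_ks_k^2)^{1/2}$, $\chi>0$ and $0<\gamma<1$. Then
$$s\leq1/\gamma\quad\Longrightarrow\quad\Big|\sum_k\omega_k\Big|\leq2\chi(s+\gamma)$$
holds with probability at least $1-4e^{1-\chi}\log_2(2/\gamma)$.
\end{lemma}

\section{The Multiscale Mirror Prox Method}\label{sec:method}
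Section~\ref{subsec:alg} defines the method and an event on which its random estimates behave well. Section~\ref{subsec:stage} analyzes one stage. Section~\ref{subsec:conv} shows that repeated stages converge linearly to the solution of a slightly perturbed game, and Section~\ref{subsec:radial} returns to problem~\eqref{eq:primal}.

\subsection{The Algorithm}\label{subsec:alg}
Fix $\epsilon,\delta\in(0,1/2]$ and let $\Lambda=\log(mn/(\epsilon\delta))$. Set
$$\eta=\frac1{200},\qquad\mu=\frac{\epsilon}{9(2+\log(2mn))},$$
and let $T=2^L$ be the least power of two with $\eta\mu T\geq4(L+2)$. Then $L=O(\Lambda)$ and $T=O(\Lambda^2/\epsilon)$. The other parameters are
\begin{gather*}
J=\lceil C_1\Lambda\rceil,\qquad\zeta=e^{-C_2\Lambda},\qquad\chi=C_3\Lambda,\\
b=\lceil70C_0\chi\sqrt{L+1}\rceil,\qquad b'=\lceil100C_0\chi J/\mu\rceil.
\end{gather*}
The constants $C_1,C_2,C_3$ are chosen sufficiently large, in this order. In particular, $600T\zeta\leq1$.

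Each matrix iterate is stored through coefficients $(\theta,s)$ with $\log X=\cB\theta+sI$. Choose a polynomial $q$ with
$$|q(\lambda)-e^\lambda|\leq\zeta/(2n)\qquad\text{for }-\log n-JT\leq\lambda\leq3.$$
On $[0,a]$, the function $e^{-\lambda}$ can be approximated to error $e^{-k}$ in degree $O(\sqrt{(a+k)k})$~\cite[Theorem~4.1]{SV2014}. So Chebyshev interpolation gives such a $q$ of degree $\tO(\epsilon^{-1/2})$. Write
$$\widetilde X=q(\log X),\qquad\widetilde G(z)=(\cB^*\widetilde X-\beta,\ -\cB y).$$
Multiplying a vector by $\widetilde X$ takes $\tO(\epsilon^{-1/2})$ products.

The method uses three operations. The first estimates $\widetilde G(z)-\widetilde G(z')$ with budget $k$:
$$\Diff(z,z',k)=\big(\Est(\widetilde X-\widetilde X',k),\ -\cB(y-y')\big).$$
The second, $\Guard(z)$, keeps traces bounded. It estimates $\tr\widetilde X$ from $\Est(\widetilde X,b)$, using $I=\frac34(B_{1+}-B_{1-})$. It returns $(y,X/2)$ if the estimate exceeds $5$, and $z$ otherwise. The third is a proximal step with {\it anchors} $a_0^t,\dots,a_L^t$:
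$$P_t(g)=\argmin_{z\in\cZ}\{\eta\langle g,z\rangle+\phi_t(z)\},\qquad\phi_t(z)=\eta\mu\psi(z)+\sum_{l=0}^L2^{-l}\KL(z,a_l^t).$$
Let $\nu=\eta\mu+\sum_l2^{-l}\geq1$ be the total weight. To compute $P_t(g)$, take the weighted average of the logarithms of $w_0$ and the anchors, subtract $\eta g/\nu$, and normalize the vector part. Optimality of $z=P_t(g)$ gives, for all $u\in\cZ$,
\begin{equation}\label{eq:threepoint}
\eta\langle g,u\rangle+\phi_t(u)=\eta\langle g,z\rangle+\phi_t(z)+\nu\KL(u,z).
\end{equation}

\begin{algorithm}
\caption{Multiscale Mirror Prox}\label{alg:main}
\begin{algorithmic}[1]
\STATE $\widehat G_0=(\Est(\widetilde X_0,b')-\beta,\ -\cB y_0)$, where $w_0=(y_0,X_0)$
\FOR{$j=0,\dots,J-1$}
\STATE $a_0=\dots=a_L=w_j$
\FOR{$t=0,\dots,T-1$}
\STATE if $t>0$, set $a_l=\mean(z^+_{t-2^l},\dots,z^+_{t-1})$ for each $l<L$ with $2^l\mid t$
\STATE set $h_l=\Diff(a_l,a_{l+1},2^lb)$ for each $l<L$ with $2^l\mid t$ \label{line:link}
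\STATE $g_t=\widehat G_j+\sum_{l<L}h_l$, \quad $z_t=P_t(g_t)$
\STATE $g_t'=g_t+\Diff(z_t,a_0,b)$, \quad $z_t'=P_t(g_t')$, \quad $z_t^+=\Guard(z_t')$ \label{line:extra}
\ENDFOR
\STATE $w_{j+1}=\mean(z_0^+,\dots,z^+_{T-1})$, \quad $\widehat G_{j+1}=\widehat G_j+\Diff(w_{j+1},w_j,b')$
\ENDFOR
\STATE Write $w_J=(y,X)$. Form $U$ by~\eqref{eq:round}, with $Y=q(\frac12\log X)$ and budget $b'$ \label{line:round}
\RETURN $\bar y$ and $U/\|U\|_F$
\end{algorithmic}
\end{algorithm}

The method is Algorithm~\ref{alg:main}. Here $a_l^t$ is the value of $a_l$ after the update in iteration $t$. One pass through the outer loop is a {\it stage}. Within a stage, we call each use of $\Diff$ in lines~\ref{line:link} and~\ref{line:extra} a {\it link}. Link $k$ has first argument $p_k$, second argument $p_k'$, and length $d_k=\|p_k-p_k'\|$. It is used during a set $I_k$ of $n_k$ consecutive iterations, and its budget is $n_kb$. Let $e_k$ and $\sigma_k$ be its error and scale from Proposition~\ref{prop:est}.

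The links in use at iteration $t$ form a path from $z_t$ to $w_j$. Consequently,
\begin{equation}\label{eq:telescope}
g_t'=\widetilde G(z_t)+o_j+\sum_{k:\,t\in I_k}e_k,\qquad\text{where }o_j=\widehat G_j-\widetilde G(w_j)\in\RR^{2m}.
\end{equation}

Define the {\it good event} by the following two conditions.
\begin{itemize}
\item[(a)] Every use of the estimator, including line~\ref{line:round}, satisfies the bound on $\sigma$ in Proposition~\ref{prop:est} and has $\|e\|_\infty\leq\chi\sigma$.
\item[(b)] In every stage $j$, the conclusion of Lemma~\ref{lem:mart} holds with $\gamma=\zeta/(72\chi)$ for the following $2m+1$ sequences: $\omega_k=n_k\langle e_k,p_k-w_j\rangle$ with $s_k=n_k\sigma_k\|p_k-w_j\|$, and each coordinate of $n_ke_k$ with $s_k=n_k\sigma_k$.
\end{itemize}
In (b), $\cF_k$ contains all randomness drawn before the matrix $\Omega$ of link $k$. Both $p_k$ and $\sigma_k$ are $\cF_k$-measurable, so~\eqref{eq:mgf} supplies the hypothesis of the lemma. The estimator is used $O(JT)$ times, always with budget at least $\chi$. By Proposition~\ref{prop:est}, \eqref{eq:tail} and a union bound, the good event has probability at least $1-\delta$ when $C_3$ is large. {\it The rest of the error analysis is deterministic and assumes this event.}

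\begin{lemma}\label{lem:bounded}
All anchors and all points $w_j,z_t^+$ have trace at most $6$, and all points $z_t,z_t'$ have trace at most $8$. Each of these points has $\|\widetilde X-X\|_1\leq\zeta/2$. If $u\in\cZ$ has trace at most $2$, then $\KL(u,z_t^+)\leq\KL(u,z_t')$.
\end{lemma}
\begin{proof}
We use induction over the iterations. The matrix parts of $g_t$ and $g_t'$ have the form $-\cB y$ with $y\in\Delta_{2m}$. By convexity of $\tr\exp$, the points $z_t,z_t'$ have trace at most $6e^\eta\leq8$. Each iteration increases the largest value of $\|\log X\|$ so far by at most $\eta+\log2\leq1$. Hence the spectrum of $\log X$ stays in the interval on which $q$ is accurate, and $\|\widetilde X-X\|_1\leq\zeta/2$.

By (a), the estimate used by $\Guard$ differs from $\tr X$ by at most $\frac32\cdot9C_0\chi/b+\zeta<1$. A point left unchanged therefore has trace at most $6$. A point that is halved had trace in $(4,8]$. Halving it changes $\KL(u,\cdot)$ by at most $2\log2-\frac12\tr X<0$. Finally, means preserve the bound $6$. \qed
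\end{proof}

\subsection{Progress in One Stage}\label{subsec:stage}
Fix a stage and write $w=w_j$ and $o=o_j$. The central quantity is the multiscale quadratic variation
$$Q=\sum_{l=0}^LQ_l,\qquad Q_l=2^{-l}\sum_{t=0}^{T-1}\|z_t-a_l^t\|^2.$$
We first show that $Q$ controls all the estimation errors. We then show that the anchors contribute a negative multiple of $Q$ to the regret. Put $\bar Q=Q+\zeta$.

\begin{lemma}\label{lem:noise}
We have $\sum_k(d_k+\zeta)^2\leq12\bar Q$. Moreover, every $u\in\cZ$ with trace at most $2$ satisfies
$$\Big|\sum_k\sum_{t\in I_k}\langle e_k,z_t-u\rangle\Big|\leq\bar Q+\|w-u\|^2.$$
\end{lemma}
\begin{proof}
A link from $a_l$ to $a_{l+1}$ has
$$d_k^2\leq\frac{2}{2^l}\sum_{t\in I_k}\big(\|z_t-a_l^t\|^2+\|z_t-a_{l+1}^t\|^2\big).$$
For fixed $l$, these links contribute at most $2Q_l+4Q_{l+1}$ to $\sum_kd_k^2$. The links from line~\ref{line:extra} contribute $Q_0$. Therefore $\sum_kd_k^2\leq6Q$. There are at most $3T$ links, so the first claim follows from $T\zeta\leq1$.

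Link $k$ applies the estimator to a matrix of trace norm at most $d_k+\zeta$. Hence (a) gives $n_k\sigma_k\leq C_0(d_k+\zeta)/b$. With $\varrho=\sqrt{12}\,C_0/b$, we obtain
\begin{equation}\label{eq:scales}
\sum_k(n_k\sigma_k)^2\leq\varrho^2\bar Q,\qquad\chi\varrho\sqrt{6(L+1)}\leq1/8.
\end{equation}
Split the sum to be bounded as
$$\sum_k\sum_{t\in I_k}\langle e_k,z_t-p_k\rangle+\sum_kn_k\langle e_k,p_k-w\rangle+\Big\langle\sum_kn_ke_k,\ w-u\Big\rangle.$$

In the first term $z_t$ depends on $e_k$, so we use no cancellation. Let $r_k$ be the average of $\|z_t-p_k\|$ over $t\in I_k$. It vanishes for links from line~\ref{line:extra}, and Jensen's inequality gives $\sum_kr_k^2\leq Q$. By (a) and~\eqref{eq:scales}, the first term has absolute value at most
$$\chi\sum_kn_k\sigma_kr_k\leq\chi\varrho\bar Q\leq\bar Q/8.$$

For the other terms we use (b). Each $p_k$ is joined to $w$ by at most $L+1$ links, so $\|p_k-w\|^2\leq6(L+1)Q$. By~\eqref{eq:scales}, the quantity $s$ in Lemma~\ref{lem:mart} is at most $\bar Q/(8\chi)$ for the second term. It is at most $\sqrt{\bar Q}/(8\chi)$ for each coordinate of $\sum_kn_ke_k$. Both bounds are below $1/\gamma$, because $Q\leq2\cdot17^2T$. The two terms are therefore bounded in absolute value by
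$$\bar Q/4+2\chi\gamma\qquad\text{and}\qquad\tfrac14\sqrt{\bar Q}\,\|w-u\|+34\chi\gamma.$$
Since $36\chi\gamma=\zeta/2\leq\bar Q/2$, the three bounds sum to at most $\bar Q+\|w-u\|^2$. \qed
\end{proof}

\begin{proposition}\label{prop:stage}
Every $u\in\cZ$ with trace at most $2$ satisfies
\begin{multline*}
\eta\sum_{t=0}^{T-1}\Big[\langle G(z_t)+o,z_t-u\rangle+\mu\big(\psi(z_t)-\psi(u)+\KL(u,z_t^+)\big)\Big]\\
\leq(L+2)\KL(u,w)+T\zeta.
\end{multline*}
\end{proposition}
\begin{proof}
Apply~\eqref{eq:threepoint} to $g_t'$ at $u$ and to $g_t$ at $z_t'$. Adding the two identities gives
\begin{align*}
\eta\langle g_t',z_t-u\rangle={}&\phi_t(u)-\phi_t(z_t)-\nu\KL(u,z_t')\\
&+\eta\langle g_t'-g_t,z_t-z_t'\rangle-\nu\KL(z_t',z_t).
\end{align*}
By Lemma~\ref{lem:pinsker}, the second line is at most $8\eta^2\|g_t'-g_t\|_*^2$. Let $k$ be the link created in line~\ref{line:extra}. Then~\eqref{eq:skew}, Lemma~\ref{lem:bounded} and (a) give $\|g_t'-g_t\|_*\leq2(d_k+\zeta)$. By Lemma~\ref{lem:noise}, the second lines sum over $t$ to at most $384\eta^2\bar Q$.

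By Lemma~\ref{lem:bounded}, the right side of the first line is at most
\begin{multline*}
\eta\mu\big(\psi(u)-\psi(z_t)-\KL(u,z_t^+)\big)\\
+\sum_{l=0}^L2^{-l}\big(\KL(u,a_l^t)-\KL(u,z_t^+)\big)-\sum_{l=0}^L2^{-l}\KL(z_t,a_l^t).
\end{multline*}
Summed over $t$, the last term is at most $-Q/32$. For the middle term, fix $l$ and divide the iterations into blocks of length $2^l$. The anchor $a_l$ is constant on each block, and its next value is the mean of the $z_t^+$ in that block. By~\eqref{eq:mean}, the sum over $t$ telescopes to at most $\KL(u,w)$. Altogether,
\begin{multline*}
\eta\sum_t\Big[\langle g_t',z_t-u\rangle+\mu\big(\psi(z_t)-\psi(u)+\KL(u,z_t^+)\big)\Big]\\
\leq(L+1)\KL(u,w)-Q/32+384\eta^2\bar Q.
\end{multline*}

By~\eqref{eq:telescope} and Lemmas~\ref{lem:bounded} and~\ref{lem:noise}, replacing $g_t'$ by $G(z_t)+o$ changes the left side by at most $\eta(\bar Q+\|w-u\|^2+9T\zeta)$. The result follows, since $384\eta^2+\eta\leq1/32$ and $\eta\|w-u\|^2\leq\KL(u,w)$. \qed
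\end{proof}

\subsection{Convergence of the Last Iterate}\label{subsec:conv}
Errors made between stages are never corrected. They accumulate in $o_J$, which we treat as a small perturbation of the game. Proposition~\ref{prop:stage} holds for all $u$ simultaneously. We may therefore compare every stage with the solution of this final perturbed game, even though that solution depends on the future.

\begin{theorem}\label{thm:game}
Let $\|A_i\|\leq1$ for all $i$, and let $\epsilon,\delta\in(0,1/2]$. With probability at least $1-\delta$, Algorithm~\ref{alg:main} returns $\bar y\in\Delta_m$ and a matrix $U$ with $\|U\|_F=1$ and $\tO(1/\epsilon)$ columns such that
$$\lmax(\cA\bar y)-\min_i\langle A_i,UU^T\rangle\leq\epsilon.$$
It uses $\tO(\epsilon^{-3/2})$ products and $\tO(N\epsilon^{-3/2})$ arithmetic operations.
\end{theorem}
\begin{proof}
By (a) and the choice of $b'$,
\begin{equation}\label{eq:offsets}
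\|o_0\|_\infty\leq\frac{2\mu}{100J},\qquad\|o_{j+1}-o_j\|_\infty\leq\frac{\mu}{100J}\big(\|w_{j+1}-w_j\|+\zeta\big).
\end{equation}
In particular, $\|o_J\|_\infty\leq\mu$. Brouwer's theorem on $\Delta_{2m}$ gives a point $u=(y^\circ,X^\circ)$ with
$$X^\circ=\tfrac1n\exp(\cB y^\circ/\mu),\qquad y^\circ\propto\exp\big(-(\cB^*X^\circ-\beta+o_J)/\mu\big).$$
These equations say that $u$ minimizes $\langle G(u)+o_J,\cdot\rangle+\mu\psi$ on $\cZ$. As in~\eqref{eq:threepoint}, every $z\in\cZ$ then has
\begin{equation}\label{eq:fixed}
\langle G(u)+o_J,z-u\rangle+\mu(\psi(z)-\psi(u))=\mu\KL(z,u).
\end{equation}
For $z$ of trace one, this implies $\langle G(u),u-z\rangle\leq2\mu+\mu\log(2mn)=\epsilon/9$. By Lemma~\ref{lem:gap}, $\gap(u)\leq\epsilon/3$, and $u$ has trace at most $2$.

Let $K_j=\KL(u,w_j)$ and $M_j=\max_{j\leq i\leq J}K_i$. In stage $j$, equations~\eqref{eq:skew} and~\eqref{eq:fixed} and Lemma~\ref{lem:pinsker} give
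\begin{align*}
\langle G(z_t)+o_j,z_t-u\rangle+\mu(\psi(z_t)-\psi(u))&=\mu\KL(z_t,u)+\langle o_j-o_J,z_t-u\rangle\\
&\geq-8\|o_j-o_J\|_\infty^2/\mu.
\end{align*}
By~\eqref{eq:offsets} and Lemma~\ref{lem:pinsker}, $\|o_j-o_J\|_\infty\leq\frac{\mu}{100}(2\sqrt{32M_j}+\zeta)$. Divide the inequality of Proposition~\ref{prop:stage} by $\eta\mu T$ and apply~\eqref{eq:mean}. This gives
$$K_{j+1}\leq\frac{K_j}4+\frac{8\|o_j-o_J\|_\infty^2}{\mu^2}+\frac{\zeta}{\eta\mu}\leq\frac{M_j}2+\frac{2\zeta}{\eta\mu}.$$
Since $M_j$ is nonincreasing, $M_{j+1}\leq M_j/2+2\zeta/(\eta\mu)$. Together with $M_0=\max\{K_0,M_1\}$, this yields $M_0\leq K_0+4\zeta/(\eta\mu)$, and then
$$K_J\leq2^{-J}K_0+8\zeta/(\eta\mu).$$
Here $K_0=\psi(u)=O(\Lambda)$, because $u$ has trace at most $2$. For large $C_1$ and $C_2$, we conclude that $\|w_J-u\|\leq\epsilon/12$. Hence $\gap(w_J)\leq2\epsilon/3$.

In line~\ref{line:round}, $\|Y-X^{1/2}\|_1\leq\zeta/2$, and so $\|Y^2-X\|_1\leq3\zeta$. By (a),
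$$\|\cB^*(UU^T-X)\|_\infty\leq\mu/10+3\zeta\leq\epsilon/9.$$
Therefore $\gap((y,UU^T))\leq\epsilon$. Lemma~\ref{lem:gap} shows that $U\neq0$ and that the normalized output has the claimed accuracy.

It remains to count the work. In one stage, each level $l<L$ creates $T/2^l$ links of budget $2^lb$. Line~\ref{line:extra} uses total budget $2Tb$. The budgets of the whole run thus sum to
$$J(L+2)Tb+(J+2)b'=\tO(1/\epsilon).$$
Each unit of budget costs $\tO(\epsilon^{-1/2})$ products. The $3/2$ powers of the budgets sum to $\tO(\epsilon^{-3/2})$, so the orthogonalizations cost $\tO(n\epsilon^{-3/2})$ operations. All remaining work is $O(mL)$ per iteration. \qed
\end{proof}

Fast matrix multiplication enters only through the orthogonalizations. Without it, the number of products is unchanged and the operation count is $\tO(N\epsilon^{-3/2}+n\epsilon^{-2})$.

\subsection{Optimization Based on the Radial Dual}\label{subsec:radial}
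Radial rescaling converts the additive guarantee of Theorem~\ref{thm:game} into an exactly feasible point with small relative error.

\begin{theorem}\label{thm:radial}
Suppose~\eqref{eq:primal} has condition number $\kappa$ in the $\ell_1$ norm, and let $\epsilon,\delta\in(0,1/2]$. An $\epsilon$-solution can be found with probability at least $1-\delta$ using $\tO((\kappa/\epsilon)^{3/2})$ products and $\tO(N(\kappa/\epsilon)^{3/2})$ arithmetic operations.
\end{theorem}
\begin{proof}
We recall the duality of~\cite{GrimmerI} in this case. If $\hat v>0$ and $\hat v\geq F(y)$, then $x=y/\hat v$ is feasible and $1+c^Tx\geq1/\hat v$. Thus $F\geq1/p^*$ everywhere. For a maximizer $x^*$ with $\|x^*\|_1\leq D$, we have $F(x^*/p^*)=1/p^*$. Hence $d^*=1/p^*\in[1/(1+\kappa),1]$, and $F$ has a minimizer of $\ell_1$ norm at most $Dd^*$.

For each power of two $v\in[1/(1+\kappa),1]$, consider the $2m$ matrices
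$$\diag(1\mp Dvc_i,\ \pm DvA_i).$$
Their norms are at most $1+\kappa v\leq3\kappa v$. The largest eigenvalues of their convex combinations are exactly the values $F(y)$ with $\|y\|_1\leq Dv$. Divide the matrices by $3\kappa v$ and apply Theorem~\ref{thm:game} with accuracy $\epsilon/(6\kappa)$, splitting $\delta$ among the $O(\log(2\kappa))$ runs.

Each run gives a point $y$. Through $U$, it also gives a lower bound $\underline F$ on $F$ over this ball such that $F(y)\leq\hat v:=\underline F+\epsilon v/2$. One run has $d^*\leq v\leq2d^*$, and for that run $\hat v\leq(1+\epsilon)d^*$. Return $y/\hat v$ from the run with the smallest $\hat v$. \qed
\end{proof}

For the Euclidean norm, the same reduction applies with the subgradient method on the ball of radius $Dv$ in place of Algorithm~\ref{alg:main}. With Lanczos eigenvectors, this gives the classical bound of $\tO((\kappa/\epsilon)^{5/2})$ products.

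\section{Characterizing the Optimal Complexity}\label{sec:lower}
This section shows that both upper bounds are tight up to logarithms. One family of instances, written in two different bases, serves for both norms.

\begin{theorem}\label{thm:lower}
There is an $\epsilon_0>0$ with the following property. Let $\kappa\geq12$ and $0<\epsilon\leq\epsilon_0$. Suppose a randomized method accesses $\cA$ only through products, and finds an $\epsilon$-solution with probability at least $1/2$ on every instance of~\eqref{eq:primal} with condition number $\kappa$. Then in the worst case it uses
\begin{align*}
\Omega\big((\kappa/\epsilon)^{3/2}\big)&\quad\text{products for the $\ell_1$ norm,}\\
\Omega\big((\kappa/\epsilon)^{5/2}\big)&\quad\text{products for the Euclidean norm.}
\end{align*}
This holds already for $m$ and $n$ polynomial in $\kappa/\epsilon$. Likewise, finding an $\epsilon$-optimal $y$ in~\eqref{eq:game} with probability at least $1/2$ requires $\Omega(\epsilon^{-3/2})$ products.
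\end{theorem}

The hard programs ask for the largest matrix that can be subtracted from a corner of a positive definite matrix while keeping it positive semidefinite. The answer is a Schur complement. Section~\ref{subsec:schur} shows that approximating it can take a constant fraction of the products needed to read the whole matrix. Section~\ref{subsec:lowerproof} deduces the theorem.

\subsection{Schur Complements of Wishart Matrices}\label{subsec:schur}
Let $\cW(k,s)$ be the law of $WW^T$, where $W$ is a $k\times s$ standard Gaussian matrix. We use the following facts about $M\sim\cW(k,k+r)$ with $r\geq4$.
\begin{itemize}
\item[(W1)] $\EE M^{-1}=I/(r-1)$. If $E$ has $j$ orthonormal columns, then $(E^TM^{-1}E)^{-1}\sim\cW(j,j+r)$. The Schur complement of the entry $M_{11}$ has law $\cW(k-1,k-1+r)$ and is independent of the first column of $M$~\cite[Section~3.2]{Muirhead}.
\item[(W2)] With probability at least $1-2e^{-t^2/2}$, the square roots of the eigenvalues of $M$ lie within $\sqrt k+t$ of $\sqrt{k+r}$~\cite[Theorem~II.13]{DS2001}.
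\item[(W3)] If $k=r$, then $\PP(\|M^{-1}\|\geq2e^2t^2/r)\leq t^{-r}$ for $t\geq1$~\cite[Proposition~10.4]{HMT2011}. Hence $\EE\|M^{-1}\|\leq C_4/r$ for some $C_4\geq1$.
\end{itemize}

Now let $M\sim\cW(d,d+r)$ with $d\geq2r$. Let $E$ consist of the first $r$ columns of the identity, and put
$$\Sigma=(E^TM^{-1}E)^{-1}\sim\cW(r,2r).$$
By (W2), with probability $1-o(1)$ as $r\to\infty$,
\begin{equation}\label{eq:sigma}
(r/9)I\preceq\Sigma\preceq9rI.
\end{equation}

\begin{proposition}\label{prop:schur}
There is a $c_0>0$ such that the following holds for all sufficiently large $r$ and all $d\geq2r$. Any randomized method that multiplies $M$ by at most $c_0d$ adaptively chosen vectors and outputs $\widehat\Sigma$ has
$$\PP\big(\|\widehat\Sigma-\Sigma\|_1\leq c_0r^2\big)\leq1/3.$$
\end{proposition}
\begin{proof}
We may assume that the method is deterministic and makes exactly $s=\lfloor c_0d\rfloor$ orthonormal queries. Let $\cF_t$ be the information after $t$ queries. Let $V_t$ hold these queries as columns, and let $V_t^\perp$ complete them to an orthonormal basis. Define
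$$\Gamma_t=V_t(V_t^TMV_t)^{-1}V_t^T,\qquad Z_t=(I-\Gamma_tM)V_t^\perp,\qquad M_t=Z_t^TMZ_t.$$
The matrices $\Gamma_t$ and $Z_t$ are $\cF_t$-measurable. The matrix $M_t$ is the Schur complement of $V_t^TMV_t$, so
\begin{equation}\label{eq:block}
M=M\Gamma_tM+V_t^\perp M_t(V_t^\perp)^T,\qquad M^{-1}=\Gamma_t+Z_tM_t^{-1}Z_t^T.
\end{equation}
By the first identity, the next query $V_t^\perp\xi$ reveals exactly $M_t\xi$. As in~\cite{BHSW2020}, rotation invariance and (W1) show by induction that $M_t\sim\cW(d-t,d-t+r)$ conditionally on $\cF_t$.

Put $K_t=E^T\Gamma_tE$ and $\Phi_t=E^TZ_tZ_t^TE$. Then~\eqref{eq:block} and (W1) give
\begin{equation}\label{eq:posterior}
\EE[\Sigma^{-1}\mid\cF_t]=K_t+\Phi_t/(r-1).
\end{equation}
Both terms are positive semidefinite, so (W3) implies $\EE\|\Phi_t\|\leq C_4$.

We next show that the known part $K_t$ grows slowly. The vector $Z_t\xi$ is the new query, orthogonalized against the old ones in the inner product defined by $M$. Hence
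$$\Gamma_{t+1}=\Gamma_t+\frac{Z_t\xi\xi^TZ_t^T}{\xi^TM_t\xi}.$$
Conditionally on $\cF_t$, the denominator is chi-squared with $d-t+r$ degrees of freedom. Therefore
$$\EE[\tr K_{t+1}-\tr K_t]\leq\frac{\EE\|\Phi_t\|}{d-t+r-2}\leq\frac{2C_4}d\qquad\text{for }t\leq d/2.$$
If $c_0\leq1/(800C_4)$, then $\EE\tr K_s\leq1/400$. By Markov's inequality, $\tr K_s\leq1/20$ and $\|\Phi_s\|\leq20C_4$ both hold with probability at least $0.9$. By~\eqref{eq:sigma} and Markov's inequality, $\EE[\tr\Sigma^{-1}\mid\cF_s]\geq1/10$ with probability $1-o(1)$.

Suppose these three $\cF_s$-measurable events hold. Then~\eqref{eq:posterior} gives $\tr\Phi_s\geq(r-1)/20\geq r/21$. So $\Phi_s$ has at least $2k$ eigenvalues that are at least $1/42$, where $k=\lfloor r/(1680C_4)\rfloor$. Choose an $\cF_s$-measurable $r\times2k$ matrix $C$ with $C^T\Phi_sC=I$ and $\|C\|^2\leq42$. The columns of $Z_s^TEC$ are orthonormal. By~\eqref{eq:block} and (W1),
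$$C^T\Sigma^{-1}C=C^TK_sC+\Psi^{-1},\qquad\text{where }\Psi\sim\cW(2k,2k+r)\text{ given }\cF_s.$$

Draw a second matrix $M'$ independently from the conditional law of $M$ given $\cF_s$, and define $\Sigma'$ and $\Psi'$ from it. The off-diagonal $k\times k$ block of $\Psi$ has the law of $W_1W_2^T$, for independent $k\times(2k+r)$ Gaussian matrices. Given $W_2$, its rows are independent Gaussian vectors with covariance $W_2W_2^T$. By (W2), this covariance is at least $(r/9)I$ with probability $1-o(1)$. In that case, the squared Frobenius distance of the block from any fixed matrix stochastically dominates $r/9$ times a chi-squared variable with $k^2$ degrees of freedom. Also $\|\Psi\|,\|\Psi'\|\leq9r$ with probability $1-o(1)$. Outside an event of probability $o(1)$, we thus have
$$\|\Psi-\Psi'\|_1\geq\frac{\|\Psi-\Psi'\|_F^2}{9r}\geq\frac{k^2}{162}.$$
When $\Sigma$ and $\Sigma'$ also satisfy~\eqref{eq:sigma},
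$$\|\Psi-\Psi'\|_1\leq81r^2\|\Psi^{-1}-\Psi'^{-1}\|_1\leq42\cdot81r^2\|\Sigma^{-1}-\Sigma'^{-1}\|_1\leq42\cdot81^2\|\Sigma-\Sigma'\|_1.$$

For small enough $c_0$, it follows that $\|\Sigma-\Sigma'\|_1>2c_0r^2$ with probability at least $0.9-o(1)$. The method gives the same output on $M$ and $M'$. If it succeeds with probability $\pi$, then by Jensen's inequality it succeeds on both with probability at least $\pi^2$. Hence $\pi^2\leq0.1+o(1)$. \qed
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{subsec:lowerproof}
Set $\alpha=\kappa/12\geq1$ and $\theta=c_0/27$. Let $\ell$ be the largest power of two with $\ell^2\leq\theta\alpha/(648\epsilon)$. Taking $\epsilon_0$ small makes $\ell$ as large as needed and ensures $\ell^2\geq2\alpha$. Put
$$r=\begin{cases}\ell^2&\text{for the $\ell_1$ norm,}\\ \ell^4&\text{for the Euclidean norm,}\end{cases}\qquad d=r\ell.$$
It suffices to show that more than $c_0d$ products are needed.

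First we choose a linear bijection $\cP$ onto the symmetric $r\times r$ matrices with
\begin{equation}\label{eq:basis}
\|\cP y\|\leq\|y\|\leq\ell^2\|\cP y\|.
\end{equation}
For the Euclidean norm, any Frobenius-orthonormal basis works. For the $\ell_1$ norm, consider the $r^2$ tensor products of $\log_2r$ factors chosen from
$$\begin{bmatrix}1&0\\0&1\end{bmatrix},\quad\begin{bmatrix}1&0\\0&-1\end{bmatrix},\quad\begin{bmatrix}0&1\\1&0\end{bmatrix},\quad\begin{bmatrix}0&1\\-1&0\end{bmatrix}.$$
They are orthogonal matrices, and they are pairwise orthogonal in the trace inner product. Each is symmetric or antisymmetric. Use the symmetric ones as the basis. Then $\|\cP y\|\leq\|y\|_1\leq r\|y\|_2=\sqrt r\,\|\cP y\|_F\leq r\|\cP y\|$, which is~\eqref{eq:basis}.

Take $M,E,\Sigma$ as in Section~\ref{subsec:schur}. Note that $r^2/d=r/\ell\to\infty$ as $\ell\to\infty$. By (W2) and concentration of the chi-squared variable $\tr\Sigma$, the following hold together with~\eqref{eq:sigma} with probability $1-o(1)$:
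\begin{equation}\label{eq:typical}
\frac{r^2}{9d}I\preceq M\preceq9dI,\qquad|\tr\Sigma-2r^2|\leq2\theta r^2.
\end{equation}
Assume these events. Rescale the first $r$ coordinates by setting
$$H=\frac{SMS}{9d},\qquad S=\diag(\ell^{-1/2}I_r,\ I_{d-r}),\qquad Y^*=(E^TH^{-1}E)^{-1}=\frac{\Sigma}{9r\ell^2}.$$
Then $\|H\|\leq1$ and $0\preceq Y^*\preceq\ell^{-2}I$. Both diagonal blocks of the positive definite matrix $H^{-1}$ have norm at most $81\ell^2$, so $H\succeq I/(162\ell^2)$. Recall that $EYE^T\preceq H$ holds exactly when $Y\preceq Y^*$. With $\tau=2(1-\theta)/(9\ell^2)$, define
$$\cM(Y)=\diag\big(EYE^T-H,\ -Y,\ \tau-\tr Y/r\big).$$
By~\eqref{eq:typical}, $\cM(Y^*)\preceq0$. We claim that
\begin{equation}\label{eq:recover}
\lmax(\cM(Y))\leq\frac{\theta}{162\ell^2}\quad\Longrightarrow\quad\|9r\ell^2Y-\Sigma\|_1\leq c_0r^2.
\end{equation}
Indeed, the first block gives $EYE^T\preceq(1+\theta)H$, and so $Y\preceq(1+\theta)Y^*$. The last block and~\eqref{eq:typical} give $\tr(Y^*-Y)\leq\theta r/\ell^2$. Therefore
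$$\|Y-Y^*\|_1\leq\tr\big((1+\theta)Y^*-Y\big)+\theta\tr Y^*\leq3\theta r/\ell^2,$$
which proves~\eqref{eq:recover}.

The hard instance of~\eqref{eq:primal} has variables $x=(t,y)$, objective $1+t$, and
$$\cA x=tI+\alpha\diag\big(E(\cP y)E^T-tH,\ -\cP y,\ t\tau-\tr(\cP y)/r\big).$$
Any product with $\cA$ can be computed from one multiplication by $M$. Since $\|\cA x\|\leq3\alpha\|x\|$, we may take $R=1/(3\alpha)$. For $t>0$, feasibility means
$$\alpha\cM(\cP y/t)\preceq(1/t-1)I.$$
In particular, $(1,\cP^{-1}Y^*)$ is feasible. Every feasible point with $t\geq1$ has
$$\frac{1-1/t}{\alpha}\,I\preceq\cP y/t\preceq Y^*\preceq\ell^{-2}I.$$
This forces $t\leq2$, and then $\|y\|\leq2$ by~\eqref{eq:basis}. So the maximum is attained, $p^*\geq2$, and we may take $D=4$. The condition number is $12\alpha=\kappa$.

An $\epsilon$-solution has $1+t\geq2/(1+\epsilon)$, which gives $t>0$ and $1/t-1\leq4\epsilon$. By the choice of $\ell$, the matrix $Y=\cP y/t$ satisfies the hypothesis of~\eqref{eq:recover}. A method using at most $c_0d$ products would therefore estimate $\Sigma$ to within $c_0r^2$ with probability at least $1/2-o(1)$. This contradicts Proposition~\ref{prop:schur}.

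For the game~\eqref{eq:game}, take $\alpha=1$ and the $\ell_1$ basis. Use the matrices $\cM(\pm P)/2$, where $P$ ranges over that basis. They have norm at most one, and their convex combinations are the matrices $\cM(\cP y)/2$ with $\|y\|_1\leq1$. By~\eqref{eq:basis} these include $\cM(Y^*)/2$, so the value of the game is at most zero. Any $\epsilon$-optimal combination then satisfies the hypothesis of~\eqref{eq:recover}, and the same contradiction follows. \qed

\begin{remark}\label{rem:rank}
The same basis shows that the rank in Theorem~\ref{thm:game} is nearly optimal. Let $n\in[1/\epsilon,2/\epsilon]$ be a power of two. Let the $A_i$ be the symmetric tensor products of size $n$ other than $I$, together with their negatives. They are traceless, so $\lmax(\cA y)\geq0$ for all $y$. A duality gap of at most $\epsilon$ then forces $|\langle A_i,X\rangle|\leq\epsilon$ for all $i$. Hence $1/\operatorname{rank}X\leq\|X\|_F^2\leq1/n+n\epsilon^2\leq3\epsilon$.
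\end{remark}

\appendix
\section{Proofs of Two Standard Estimates}

\subsection{Proof of Lemma~\ref{lem:pinsker}}
The distance bound holds because $2^2+16^2\leq17^2$. Let $x_i$ and $x_i'$ be the diagonal entries of $X$ and $X'$ in an eigenbasis of $X-X'$. Then $\|X-X'\|_1=\sum_i|x_i-x_i'|$. Quantum relative entropy does not increase when both matrices are replaced by their diagonals. The matrix part of $\KL(z,z')$ is therefore at least
$$\sum_i\Big(x_i\log\frac{x_i}{x_i'}-x_i+x_i'\Big)\geq\sum_i\frac{(x_i-x_i')^2}{2(x_i+x_i')}\geq\frac{\|X-X'\|_1^2}{2(\tr X+\tr X')}\geq\frac{\|X-X'\|_1^2}{32}.$$
The first inequality is Taylor's theorem and the second is Cauchy--Schwarz. The same computation bounds the vector part below by $\|y-y'\|_1^2/4$. \qed

\subsection{Proof of Lemma~\ref{lem:mart}}
Fix $\rho>0$. Replace $\omega_k$ and $s_k$ by zero whenever $\sum_{i\leq k}s_i^2>\rho^2$, which is an $\cF_k$-measurable condition. After this change, the partial products of $\exp(\pm\omega_k/\rho-s_k^2/\rho^2)$ form a supermartingale for either sign. Markov's inequality gives, for the original variables,
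$$\PP\Big(s\leq\rho\ \text{ and }\ \Big|\sum_k\omega_k\Big|>\chi\rho\Big)\leq2e^{1-\chi}.$$
Take a union bound over $\rho=2^j\gamma$ with $0\leq j\leq\lceil2\log_2(1/\gamma)\rceil$. There are at most $2\log_2(2/\gamma)$ such values. If $s\leq1/\gamma$, one of them satisfies $s\leq\rho\leq2(s+\gamma)$. \qed

\end{document}
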